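\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\hk}{hk}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\On}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gO}{\mathfrak{O}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\cH}{\mathcal{H}}
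\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\tp}[1]{{}^t{#1}}

\begin{document}

\title[Distinguished Generic Representations]{Distinguished Generic
Representations and Orthogonal Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\Q_p$. We show that an irreducible generic
representation of $\GL_n(F)$ is distinguished by some orthogonal group exactly
when each of its essentially square-integrable factors has central character
trivial at $-1$. No condition is placed on $n$ or $p$. For odd $p$, we find
the dimension of the space of invariant linear forms for every generic
representation and every orthogonal group. For $p=2$, we find it for the
Steinberg representation and, when $n$ is odd, for depth-zero supercuspidal
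representations, where multiplicity one fails. We also show that a cuspidal
automorphic representation satisfying the local condition at every place has a
nonzero period over some orthogonal group.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$. Our aims are (1) to decide which
generic representations of $\GL_n(F)$ carry a nonzero linear form invariant
under an orthogonal group in $n$ variables, and (2) to count these forms. We
achieve the first aim for all $p$ and the second for all odd $p$.

\subsection{Results for arbitrary $p$}

Call an irreducible representation \emph{even} or \emph{odd} according as $-1$
acts on it by $1$ or $-1$. An irreducible generic representation of $\GL_n(F)$
is a product
$$\pi=\delta_1\times\cdots\times\delta_l,\qquad \delta_i=\St_{k_i}(\rho_i),$$
of generalized Steinberg representations attached to supercuspidal
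representations $\rho_i$. The first statement of our main theorem,
Theorem~\ref{main}, is that \emph{$\pi$ is distinguished by some orthogonal
group if and only if every $\delta_i$ is even.}

We record all the multiplicities at once in the element
$$\mm(\pi)=\sum_V\dim\Hom_{\On(V)}(\pi,1)\,[V]$$
of the group ring of the Witt group of $F$. Here $V$ runs over the isometry
classes of $n$-dimensional quadratic spaces. We show that
$\mm(\pi)=\mm(\delta_1)\cdots\mm(\delta_l)$, and that the higher homology of
$\On(V)$ with coefficients in $\pi$ vanishes.

\subsection{Explicit multiplicities}

Suppose $p$ is odd. For every supercuspidal $\rho$ we prove that
\begin{equation}\label{gen}
\sum_{k\ge0}\mm(\St_k(\rho))\,t^k=\frac1{1-t^2}\,
\exp\Bigl(\mm(\rho)\bigl(t+\tfrac{t^3}3+\tfrac{t^5}5+\cdots\bigr)\Bigr).
\end{equation}
Zou has determined $\mm(\rho)$ (see Theorem~\ref{zou}), so this gives
$\dim\Hom_{\On(V)}(\pi,1)$ for all generic $\pi$ and all $V$. To state some
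consequences, put $w(\pi)=\prod_i w(\delta_i)$, where
$$w(\St_k(\rho))=\begin{cases}
k+1,&\text{if $\rho$ is even,}\\
1,&\text{if $\rho$ is odd and $k$ is even,}\\
0,&\text{if $\rho$ and $k$ are odd.}\end{cases}$$
The sum of the multiplicities over all $V$ is $w(\pi)^2$, and if this is
nonzero then the split orthogonal groups distinguish $\pi$. When $n\ge3$ is
odd, we have
\begin{equation}\label{oddn}
\dim\Hom_{\On(V)}(\pi,1)=\begin{cases}
v(v+1)/2,&\text{if $\On(V)$ is split,}\\
v(v-1)/2,&\text{otherwise,}\end{cases}
\end{equation}
with $v=w(\pi)/2$. The main theorem of Hakim and Lansky \cite{HL} is the case
of \eqref{oddn} in which $\pi$ is tame supercuspidal, so that $v=1$.

That theorem does not extend to $p=2$. By Theorem~\ref{dyadic}, a depth-zero
supercuspidal representation then satisfies \eqref{oddn} with a larger $v$.
For $\GL_3(\Q_2)$ the two dimensions are $15$ and $10$.

\subsection{Related work}

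For odd $p$, supercuspidal representations were treated by Hakim and Mao
\cite{HzM} in depth zero, by Hakim and Lansky \cite{HL} and Hakim \cite{Ha} in
the tame case, and by Zou \cite{Z1} in general. Wang and Zou \cite{WZ} treated
the Steinberg representation, again for odd $p$. Zou's theorem is an input to
our proof of \eqref{gen}. It is not used for the results valid for all $p$.

Jacquet \cite{Ja} conjectured that orthogonal periods detect the image of the
metaplectic correspondence of Flicker and Kazhdan \cite{FK}. A local version,
for tempered representations, is Conjecture~1.1 of \cite{WZ}. Evenness of the
$\delta_i$ is the condition that describes the image of the local
correspondence (see \cite{FK} and \cite[\S3]{Z2}). Thus, with multiplicity
taken to mean $\sum_V\dim\Hom_{\On(V)}(\pi,1)$, our criterion is the first
part of that conjecture. The second part expresses this sum through Whittaker
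dimensions on the double cover. For odd $p$, our value $w(\pi)^2$ is the one
predicted by Zou's formula for those dimensions. (The formula is conditional in
\cite[Theorem~4.7]{Z2}; an unconditional computation in terms of types is given
in \cite{Z3}.) Our proofs make no use of covering groups. In the appendix we
prove a global result in the direction of Jacquet's conjecture: a cuspidal
automorphic representation that satisfies our condition at every place has a
nonzero period over some orthogonal group.

Several of our tools are borrowed. The orbit analysis in \S\ref{orbits} is the
geometric lemma of \cite{BZ}, in the form developed in \cite{Of} and \cite{Ya};
compare \cite[\S6]{FLO}. The use of Euler characteristics follows Prasad
\cite{Pr}. Function spaces are studied as Hecke algebra modules in \cite{CS},
\cite{Sh} and \cite{Z3}, and Lemma~\ref{fg} is a variant of a finiteness theorem
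in \cite{AAG}. We add two ideas. One is to evaluate an orthogonal period on
vectors built from a symplectic period, which reduces existence to a character
computation. The other is to read Euler characteristics from a Hilbert series,
which lets us compare square-integrable representations with supercuspidal ones.

Some questions are not settled here. For $p=2$ we do not compute
$\mm(\delta)$ in general, and we do not show that the distinguishing group can
always be taken to be split. In the global theorem, too, the group is not shown
to be split.

\section{Notation and background}\label{notation}

Let $\gO$, $\varpi$ and $\f$ be the ring of integers, a prime element and the
residue field of $F$, and let $q=|\f|$. A subscript indicates the same objects
for an extension of $F$. Put $G_n=\GL_n(F)$ and $\nu=|\det|$. Representations
are smooth and complex. Parabolic induction $\times$ and the Jacquet functors
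$\Jac_{a,b}$ are normalized. For irreducible $\pi$, let $\ex(\pi)$ be the real
number such that $\nu^{-\ex(\pi)}\pi$ has unitary central character. By
\cite{GK}, the contragredient $\pi^\vee$ is equivalent to
$g\mapsto\pi(\tp g^{-1})$. Hence $\pi$ and $\pi^\vee$ have equivalent
restrictions to every orthogonal group.

We use the following facts from \cite{Ze}. For supercuspidal $\rho$, the product
$\nu^a\rho\times\nu^{a+1}\rho\times\cdots\times\nu^b\rho$ has a unique
irreducible quotient $\St[a,b]$ and a unique irreducible subrepresentation
$Z[a,b]$. When $b=-a=(k-1)/2$ we call these $\St_k(\rho)$ and $Z_k(\rho)$. The
$\St_k(\rho)$ are the essentially square-integrable representations. The nonzero
Jacquet modules of $\St[a,b]$ for maximal parabolic subgroups are the
$\St[c+1,b]\otimes\St[a,c]$. A \emph{standard module} is a product
$\delta_1\times\cdots\times\delta_l$ of essentially square-integrable
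representations with $\ex(\delta_1)\ge\cdots\ge\ex(\delta_l)$. Every
irreducible generic representation is a standard module.

Quadratic spaces are nondegenerate; our reference for them is \cite{OM}. Let
$\cW$ be the Witt group of $F$. In $\Z[\cW]$ we have $[V][V']=[V\perp V']$, and
hyperbolic spaces have class $1$. Let $D$ be the anisotropic space of dimension
four, and put
$$N=|F^\times/F^{\times2}|,\qquad
\mu=\sum_{a\in F^\times/F^{\times2}}[\langle a\rangle].$$
Thus $N=4$ for odd $p$. A line or a hyperbolic plane is determined by its
dimension and discriminant. In all other cases of positive dimension there are
two spaces with a given dimension and discriminant, and their classes differ by
the factor $[D]$.

Let $\aug:\Z[\cW]\to\Z$ be the augmentation, and let $\gamma$ be a character of
$\cW$ with $\gamma([D])=-1$, extended linearly. An anisotropic plane represents
$N/2$ square classes, so $\mu^2=N+\frac N2\sum[V]$, the sum being over the
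anisotropic planes. These cancel in pairs under $\gamma$, so $\gamma(\mu)^2=N$.
Multiplying $\gamma$ by $(-1)^{\dim}$ if necessary, we assume that
$\gamma(\mu)=\sqrt N$.

For a representation $\pi$ of $G_n$, let
$$\rH_i(\pi)=\bigoplus_{\dim V=n}\rH_i(\On(V),\pi)$$
denote smooth homology, graded by $\cW$. It is unchanged when $\pi$ is twisted
by a power of $\nu$. When they are finite, $\mm(\pi)$ is the graded dimension of
$\rH_0(\pi)$, and $\ee(\pi)$ denotes the alternating sum of the graded
dimensions of the $\rH_i(\pi)$. For the trivial representation of $G_0$, both
equal $1$.

\begin{lemma}\label{twochars}
Let $n\ge3$ be odd. If $\aug(\mm(\pi))=Nv^2$ and
$\gamma(\mm(\pi))=\sqrt N\,v$, then \eqref{oddn} holds.
\end{lemma}

\begin{proof}
Scaling a quadratic form does not change its orthogonal group. Hence
$\mm(\pi)=(m_++m_-[D])\mu$, where $m_+$ and $m_-$ are the two dimensions in
\eqref{oddn}. The hypotheses say that $m_++m_-=v^2$ and $m_+-m_-=v$.
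\end{proof}

\section{Distinguished representations: existence}

\subsection{Orbits on Grassmannians}\label{orbits}

Let $\pi_1$ and $\pi_2$ be representations of finite length of $G_{n_1}$ and
$G_{n_2}$, and let $\dim V=n=n_1+n_2$. Realize $\pi_1\times\pi_2$ by sections
over the Grassmannian of $n_1$-dimensional subspaces $L\subset V$. By Witt's
theorem, the $\On(V)$-orbits are the isometry classes of such $L$. They give a
finite filtration whose quotients are compactly induced from the stabilizers.

Let $L_0=L\cap L^\perp$ have dimension $c$, and write $L=L_0\perp L_1$ and
$L^\perp=L_0\perp L_2$. Then $[V]=[L_1][L_2]$. As $V$ varies, the orbits with a
given $c$ correspond bijectively to the pairs of isometry classes $(L_1,L_2)$.
The stabilizer of $L$ is $(G_c\times\On(L_1)\times\On(L_2))\ltimes U_0$, where
$U_0$ is the unipotent radical of the stabilizer of $L_0$ in $\On(V)$. The
image of $U_0$ in $\GL(L)\times\GL(V/L)$ is the unipotent radical of the
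stabilizer of $(L_0,L_0^\perp/L)$. By Shapiro's lemma, the homology of the
quotient attached to $L$ is therefore
\begin{equation}\label{orbit}
\rH_*\bigl(G_c\times\On(L_1)\times\On(L_2),\
\nu\otimes\Jac_{c,n_1-c}(\pi_1)\otimes\Jac_{n_2-c,c}(\pi_2)\bigr).
\end{equation}
Here $g\in G_c$ acts through $g$ on the first of the four blocks and through
$\tp g^{-1}$ on the last. The character $\nu$ of $G_c$ collects the
normalizations of the two Jacquet modules and of the induction, and the modulus
of the stabilizer:
$$\tfrac12(n_1-c)+\tfrac12(n_2-c)+\tfrac12n-(n-c-1)=1.$$

\begin{lemma}\label{open}
Suppose that $\ex(\beta)\le\ex(\alpha)$ whenever $c>0$,
$\alpha\otimes\alpha'$ is an irreducible subquotient of
$\Jac_{c,n_1-c}(\pi_1)$, and $\beta'\otimes\beta$ is an irreducible subquotient
of $\Jac_{n_2-c,c}(\pi_2)$. Then
$\rH_*(\pi_1\times\pi_2)\cong\rH_*(\pi_1)\otimes\rH_*(\pi_2)$, compatibly with
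the gradings. In particular, for a standard module,
$$\rH_*(\delta_1\times\cdots\times\delta_l)\cong
\rH_*(\delta_1)\otimes\cdots\otimes\rH_*(\delta_l).$$
\end{lemma}

\begin{proof}
Let $c>0$. The central element $\varpi\in G_c$ acts on the corresponding
subquotient of the coefficients in \eqref{orbit} by a scalar of absolute value
$q^{-c(1+\ex(\alpha)-\ex(\beta))}<1$. Central elements act trivially on
homology, so \eqref{orbit} vanishes. The orbits with $c=0$ give the tensor
product, by the K\"unneth formula.

For a standard module, take $\pi_1=\delta_1$ and
$\pi_2=\delta_2\times\cdots\times\delta_l$. The description of the Jacquet
modules of the $\delta_i$ and the geometric lemma give
$\ex(\beta)\le\ex(\delta_2)\le\ex(\delta_1)\le\ex(\alpha)$. Now use induction
on $l$.
\end{proof}

\subsection{Pairing an orthogonal and a symplectic period}\label{pairing}

With the appendix in mind, we allow $F$ to be archimedean until the end of the
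proof of Proposition~\ref{char}. Let $\pi$ be an irreducible representation of
$G_n$ with character $\Theta_\pi$. Put $I(\pi,s)=\nu^s\pi\times\nu^{-s}\pi$, and
let $P\subset G_{2n}$ be the inducing parabolic subgroup. Regard
$\pi\otimes\pi^\vee$ (completed, if $F$ is archimedean) as a space of trace
class operators. We may realize $I(\pi,-\frac12)$ as the space of smooth
functions $f:G_{2n}\to\pi\otimes\pi^\vee$ such that
\begin{equation}\label{model}
f\left(\begin{pmatrix}a_1&*\\0&a_2\end{pmatrix}g\right)
=\nu(a_1a_2^{-1})^{(n-1)/2}\,\pi(a_1)f(g)\pi(\tp a_2).
\end{equation}

Let $G_{2n}$ act on matrices by $g\cdot x=gx\,\tp g$, and let $\On_{2n}$ be the
stabilizer of $x_0=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
On $P\cap\On_{2n}$ we have $a_2=\tp a_1^{-1}$, and the modulus character is
$\nu(a_1)^{n-1}$. So
$$\ell(f)=\int_{(P\cap\On_{2n})\backslash\On_{2n}}\tr f(h)\,dh$$
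is an $\On_{2n}$-invariant linear form on $I(\pi,-\frac12)$.

Let $X^{\rm alt}\cong G_{2n}/\Sp_{2n}$ be the set of invertible alternating
matrices. Its closed subset consisting of the matrices
$y(a,c)=\left(\begin{smallmatrix}c&a\\-\tp a&0\end{smallmatrix}\right)$, with
$a\in G_n$ and $c$ alternating, is a $P$-orbit. For
$\Phi\in C_c^\infty(X^{\rm alt})$ define
$$f_\Phi(g)=\int_{G_n}\int\Phi\bigl(g^{-1}\cdot y(a,c)\bigr)\,
\nu(a)^{(1-n)/2}\,\pi(a)\,dc\,da.$$
An element of $P$ sends $a$ to $a_1a\,\tp a_2$ and multiplies $dc$ by
$\nu(a_1)^{n-1}$. Hence $f_\Phi$ satisfies \eqref{model}, and
$\Phi\mapsto f_\Phi$ is a $G_{2n}$-map
$C_c^\infty(X^{\rm alt})\to I(\pi,-\frac12)$.

\begin{proposition}\label{char}
If $\pi$ is a product $\delta_1\times\cdots\times\delta_l$ of even essentially
square-integrable representations, then $\ell(f_\Phi)\ne0$ for some $\Phi$.
\end{proposition}

\begin{proof}
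The map $y\mapsto\xi=yx_0$ identifies $X^{\rm alt}$, equivariantly for
$\On_{2n}$, with the set of invertible elements of the Lie algebra
$\mathfrak o_{2n}$. It sends $y(a,c)$ to
$\left(\begin{smallmatrix}a&c\\0&-\tp a\end{smallmatrix}\right)$. Thus
$\ell(f_\Phi)$ is an integral over the pairs $(\xi,L)$ in which $L$ is a
$\xi$-stable Lagrangian subspace. The integrand is $\Phi(\xi)\Theta_\pi(a)$
times a power of $\nu(a)$, where $a=\xi|_L$.

Over the set of $\xi$ with distinct eigenvalues, $(\xi,L)\mapsto\xi$ is a finite
covering. Its Jacobian is the absolute value of the determinant of
$\mathrm{ad}\,\xi$ on the quotient of $\mathfrak o_{2n}$ by the stabilizer of
$L$. This equals $\prod_{i<j}|\lambda_i+\lambda_j|$, where the $\lambda_i$ are
the eigenvalues of $a$. Put
$\Delta(a)=\nu(a)^{(1-n)/2}\prod_{i<j}|\lambda_i-\lambda_j|$. Both $\nu(a)$ and
$\prod_{i<j}|\lambda_i^2-\lambda_j^2|$ depend only on $\xi$. So on this set the
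distribution $\Phi\mapsto\ell(f_\Phi)$ is a positive function times
\begin{equation}\label{sumL}
\sum_L(\Delta\Theta_\pi)(\xi|_L).
\end{equation}

Let $\delta_i$ be a representation of $G_{n_i}$. Take $\xi=\diag(a,-\tp a)$
with distinct eigenvalues, where $a=\diag(a_1,\dots,a_l)$ and each
$a_i\in G_{n_i}$ has irreducible characteristic polynomial. There are $2^l$
stable Lagrangian subspaces, and the restrictions of $\xi$ to them are conjugate
to the matrices $\diag(\pm a_1,\dots,\pm a_l)$. The formula for induced
characters \cite{vD} gives
$$(\Delta\Theta_\pi)(a)=\sum_\tau\prod_i(\Delta\Theta_{\delta_i})(a_{\tau(i)}),$$
where $\tau$ runs over the permutations with $n_{\tau(i)}=n_i$ for all $i$.
Since each $\delta_i$ is even, this is unchanged by the signs. Hence
\eqref{sumL} equals $2^l(\Delta\Theta_\pi)(a)$.

By the orthogonality relations, no $\Theta_{\delta_i}$ vanishes identically on
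the regular elliptic set. A symmetrized product of nonzero functions is nonzero,
because a symmetric algebra is a domain. So $(\Delta\Theta_\pi)(a)\neq0$ on a
nonempty open set of such $a$, and we may choose $a$ in it so that $\xi$ has
distinct eigenvalues.
\end{proof}

\begin{theorem}\label{exist}
Let $F$ be $p$-adic. An essentially square-integrable representation $\delta$
satisfies $\rH_0(\delta)\ne0$ if and only if it is even.
\end{theorem}

\begin{proof}
Evenness is necessary because $-1\in\On(V)$. Suppose $\delta$ is even. The two
segments defining $I(\delta,-\frac12)$ are linked. This representation therefore
has length two, its irreducible quotient is generic, and its irreducible
subrepresentation $u$ is the Langlands quotient of $I(\delta,\frac12)$; see
\cite[\S9]{Ze} and \cite[\S4]{Ta}.

An irreducible generic representation has no nonzero $\Sp_{2n}$-invariant linear
form \cite{HR}. Hence $C_c^\infty(X^{\rm alt})$ has no irreducible generic
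quotient, and every $f_\Phi$ lies in $u$. By Proposition~\ref{char}, $\ell$ is
nonzero on $u$. It follows that $\rH_0(I(\delta,\frac12))\ne0$. By
Lemma~\ref{open}, this space is $\rH_0(\delta)\otimes\rH_0(\delta)$.
\end{proof}

\section{Simple types and Euler characteristics}

\subsection{Parameters}\label{types}

We recall what we need from \cite[Chapters 5--8]{BK1}, \cite{BK2} and
\cite{SZ}. Let $G=G_n$, and fix an endo-class of simple characters whose degree
divides $n$. It provides the following objects.
\begin{itemize}
\item A field $E\subset M_n(F)$ of that degree, with centralizer $M_r(E)$, where
$r=n/[E:F]$. We choose coordinates in which $\gO^n=\gO_E^r$.
\item Compact open subgroups $J^1$ and $J=\GL_r(\gO_E)J^1$ that preserve each
lattice $\varpi_E^i\gO_E^r$. The group $J^1$ acts trivially on the successive
quotients of these lattices, and $J/J^1=\GL_r(\f_E)$.
\item An irreducible representation $\kappa$ of $J$, called a $\beta$-extension.
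\end{itemize}
In depth zero, $E=F$, $J=\GL_n(\gO)$ and $\kappa=1$.

Write $Q=|\f_E|^r=q^f$, and let $\sT=\F_Q^\times$ be the elliptic maximal torus
of $\GL_r(\f_E)$. Let $\theta$ be a character of $\sT$ whose orbit under
$\mathrm{Gal}(\F_Q/\f_E)$ has $d$ elements, and put $k=r/d$. We call $\theta$
\emph{regular} if $k=1$. The character $\theta$ factors through the norm to the
extension of $\f_E$ of degree $d$, and so determines a cuspidal representation
$\sigma$ of $\GL_d(\f_E)$. Let $J_\theta\subset J$ be the preimage of the
parabolic subgroup of type $(d,\dots,d)$. Let
$\varepsilon\in C^\infty(J_\theta)$ be a primitive idempotent belonging to the
representation $\kappa\otimes\sigma^{\otimes k}$ of $J_\theta$.

\begin{itemize}
\item[\textbf{T1.}] The pair $(J_\theta,\kappa\otimes\sigma^{\otimes k})$ is a
type for the Bernstein block of $\St_k(\rho_\theta)$, where $\rho_\theta$ is a
supercuspidal representation of $G_{n/k}$ with the given endo-class. Up to
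unramified twist, every such supercuspidal representation arises in this way.
The functor $\pi\mapsto\varepsilon\pi$ is an equivalence from the block to the
category of modules over $\cH=\varepsilon C_c^\infty(G)\varepsilon$.

\item[\textbf{T2.}] The algebra $\cH$ is the affine Hecke algebra of $\GL_k$
with parameter $|\f_E|^d$. Its basis element $T_w$, for $w\in\Z^k\rtimes S_k$,
is supported in $J_\theta wJ_\theta$. Here $w$ is realized as a block monomial
matrix whose nonzero blocks have the form $\varpi_E^a1_d$.

\item[\textbf{T3.}] Modules over the finite Hecke algebra
$\cH_0=\varepsilon C^\infty(J)\varepsilon$ are parametrized by representations
of $S_k$. The equivalence in T1 is compatible with parabolic induction. The
$\cH_0$-modules attached to $\St_k(\rho_\theta)$ and $Z_k(\rho_\theta)$ are the
sign and the trivial module.
\end{itemize}
In particular, $-1$ acts on $\St_k(\rho_\theta)$ by $\kappa(-1)\theta(-1)$.

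For a finite-dimensional $\cH_0$-module $Y$, define an alternating sum of
multiplicities of hook partitions by
$$\hk(Y)=\sum_{j=1}^k(-1)^{j-1}\,[Y:(j,1^{k-j})].$$
This is $(-1)^{k-1}$ times the trace of a $k$-cycle on the corresponding
representation of $S_k$. It therefore vanishes on modules induced from proper
parabolic subalgebras. Let $R(\theta)=(-1)^{r-1}R_\sT^\theta$ be the signed
Deligne--Lusztig virtual representation of $\GL_r(\f_E)$. By Green's description
of the characters of this group \cite{Gr}, $R(\theta)$ is the same alternating
sum of the hook constituents of $\sigma\times\cdots\times\sigma$. So for an
admissible representation $\Sigma$ of $J$ we have the equality of virtual
dimensions
\begin{equation}\label{green}
\hk(\varepsilon\Sigma)=\dim\Hom_J(\kappa\otimes R(\theta),\Sigma).
\end{equation}

\subsection{A finiteness lemma}

Fix $V$, and let $X\cong G/\On(V)$ be the set of its Gram matrices. Put
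$X^+=X\cap M_n(\gO)$ and $G^+=G\cap M_n(\gO)$. Let $\cH^+$ consist of the
elements of $\cH$ supported in $G^+$. By T2 it is spanned by the $T_w$ with
$w\in\Z_{\ge0}^k\rtimes S_k$, so it is the usual polynomial part of the affine
Hecke algebra. That is,
$$\cH^+=\cH_0\otimes\mathcal A=\mathcal A\otimes\cH_0,\qquad
\mathcal A=\C[y_1,\dots,y_k],$$
where the $y_i$ are the Bernstein generators. In particular, $\cH^+$ is
noetherian. Put
$$\cM=\varepsilon C_c^\infty(X),\qquad \cM^+=\varepsilon C_c^\infty(X^+).$$
Grade $\cH^+$ by $2\val\det$ and $\cM^+$ by $\val\det$. Then $\cM^+$ is a graded
$\cH^+$-module with finite-dimensional pieces. The degree zero part of $\cH^+$
is $\cH_0$, and the $y_i$ have positive degree. The scalar matrix $\varpi$ gives
a central element $z\in\cH^+$ of positive degree, and we have
$\cH=\cH^+[z^{-1}]$ and $\cM=\cM^+[z^{-1}]$.

\begin{lemma}\label{fg}
The $\cH^+$-module $\cM^+$ is finitely generated.
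\end{lemma}

\begin{proof}
Let $K$ be a principal congruence subgroup under which $\varepsilon$ is
bi-invariant. We first show that $C_c^\infty(X^+)^K$ is finitely generated over
$C_c^\infty(K\backslash G^+/K)$.

Fix a large integer $C$. Let $x\in X^+$ have elementary divisors with valuations
$e_1\le\cdots\le e_n$. Only finitely many $K$-orbits have $e_1\le1$ and
$e_{i+1}-e_i<C$ for all $i$. For any other $x$, we find $g\in G^+$ and
$x'\in X^+$ with
$$KgK\cdot x'=K\cdot x,\qquad \val\det x'<\val\det x.$$
Then $1_{KgK}*1_{K\cdot x'}$ is a positive multiple of $1_{K\cdot x}$, and
finite generation follows by induction.

If $e_1\ge2$, take $g=\varpi$. Suppose instead that $e_{i+1}-e_i\ge C$. Since
$\GL_n(\gO)$ normalizes $K$, the Jordan splitting \cite[\S91C]{OM} lets us
assume that $x=\diag(x_1,x_2)$, where $x_1$ has the first $i$ elementary
divisors. Take $g=\diag(1_i,\varpi1_{n-i})$ and $x'=\diag(x_1,\varpi^{-2}x_2)$.
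By the Iwahori factorization, $KgK$ is a union of cosets
$K\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)g$ with $b$ integral.
Now
$$\begin{pmatrix}1&b\\0&1\end{pmatrix}\cdot x=
\begin{pmatrix}1&0\\c&1\end{pmatrix}\cdot
\diag\bigl((1+u_1)x_1,\,(1+u_2)x_2\bigr),$$
where $u_1=bx_2\,\tp b\,x_1^{-1}$, $c=x_2\,\tp b\,x_1^{-1}(1+u_1)^{-1}$ and
$u_2=-cb$. All three are divisible by $\varpi^C$. Since $u_jx_j$ is symmetric,
$(1+u_j)x_j=(1+u_j)^{1/2}\cdot x_j$, the square root being given by the binomial
series. For large $C$ the displayed matrix thus lies in $K\cdot x$, as required.

Let $v_1,\dots,v_s$ be generators of $C_c^\infty(X^+)^K$. By T1, the component
of $v_i$ in our block is a finite sum $\sum_jh_{ij}w_{ij}$ with
$h_{ij}\in C_c^\infty(G)$ and $w_{ij}\in\cM$. Choose $a$ such that every
$h_{ij}$ is supported in $\varpi^{-a}G^+$. For $h$ supported in $G^+$ we have
$$\varepsilon hv_i=\sum_j(\varepsilon hh_{ij}\varepsilon)w_{ij}
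\in\sum_j\cH^+z^{-a}w_{ij}.$$
So $\cM^+$ is contained in a finitely generated module over the noetherian
algebra $\cH^+$.
\end{proof}

Since $\cH_0$ is semisimple, $\cM^+$ has a minimal graded projective resolution
with terms $\cH^+\otimes_{\cH_0}Y_i$, where
$$Y_i=\Tor_i^{\cH^+}(\cH_0,\cM^+)=\Tor_i^{\mathcal A}(\C,\cM^+).$$
These spaces are finite-dimensional, and they vanish for $i>k$ by the Koszul
complex. The space $Y_k$ consists of the elements of $\cM^+$ killed by all the
$y_i$. Such elements are killed by $z$, which acts injectively. So $Y_k=0$.

\begin{proposition}\label{EP}
Let $\pi$ be an irreducible representation in the block of
$\St_k(\rho_\theta)$. Then $\rH_i(\pi)$ is finite-dimensional, and it vanishes
for $i\ge k$. The coefficient of $[V]$ in $\ee(\pi)$ is
$\sum_i(-1)^i\dim\Hom_{\cH_0}(Y_i,\varepsilon\pi)$.
\end{proposition}

\begin{proof}
Inverting $z$ gives a projective resolution of $\cM$ with terms
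$\cH\otimes_{\cH_0}Y_i$. It computes
$$\Ext^i_\cH(\cM,\varepsilon\pi)=\Ext^i_G(C_c^\infty(X),\pi)
=\rH_i(\On(V),\pi^\vee)^*\cong\rH_i(\On(V),\pi)^*.\qedhere$$
\end{proof}

\subsection{Generalized Steinberg representations}

Let $\rho$ be a supercuspidal representation of $G_m$. For $1\le j\le k$ put
$I_j=\St[j+1,k]\times Z[1,j]$. By \cite[\S2]{Ze}, there are irreducible
representations $\eta_1=\St[1,k],\ \eta_2,\ \dots,\ \eta_k=Z[1,k]$ and exact
sequences
\begin{equation}\label{hooks}
0\to\eta_j\to I_j\to\eta_{j+1}\to0,
\end{equation}
where $\eta_{k+1}=0$. By T3 and Pieri's rule, the $\cH_0$-module attached to
$\eta_j$ is the hook $(j,1^{k-j})$. Lemma~\ref{open} gives
\begin{equation}\label{Ij}
\rH_*(I_j)\cong\rH_*(\St_{k-j}(\rho))\otimes\rH_*(Z_j(\rho)).
\end{equation}
Define
$$\bb_k(\rho)=\sum_{j=1}^k(-1)^{j-1}\ee(\eta_j),\qquad
S_\rho(t)=\sum_{k\ge0}\mm(\St_k(\rho))\,t^k.$$

\begin{proposition}\label{series}
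We have $\rH_i(\St_k(\rho))=0$ for $i>0$. Moreover,
$$S_\rho(t)=\Bigl(\sum_{k\ge0}\ee(Z_k(\rho))(-t)^k\Bigr)^{-1}
=\exp\Bigl(\sum_{k\ge1}\bb_k(\rho)\frac{t^k}k\Bigr).$$
\end{proposition}

\begin{proof}
We prove the vanishing by induction on $k$. By \eqref{Ij}, the induction
hypothesis and Proposition~\ref{EP}, we have $\rH_i(I_j)=0$ for $i\ge j$.
Descending induction on $j$ in \eqref{hooks} gives $\rH_i(\eta_j)=0$ for
$i\ge j$. Now take $j=1$.

Write $s_j=\mm(\St_j(\rho))$ and $z_j=\ee(Z_j(\rho))$, and put $\eta_0=0$. Then
$\ee(\eta_j)+\ee(\eta_{j+1})=s_{k-j}z_j$ for $0\le j\le k$. For $k\ge1$ it
follows that
$$\sum_{j=0}^k(-1)^js_{k-j}z_j=0,\qquad
\sum_{j=0}^k(-1)^j(k-j)s_{k-j}z_j=\bb_k(\rho).$$
The first relation gives the first formula. The second then says that
$tS_\rho'/S_\rho=\sum_k\bb_k(\rho)t^k$.
\end{proof}

\begin{lemma}\label{oddrho}
If $\rho$ is odd, then $S_\rho(t)=(1-t^2)^{-1}$. In particular,
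$\bb_k(\rho)=2$ for even $k$.
\end{lemma}

\begin{proof}
We have $\rH_*(\rho)=0$, since $-1$ is central in $\On(V)$. Let $k\ge2$. By
\eqref{Ij}, $\rH_0(I_1)=0$, and hence $\rH_0(\eta_2)=0$. The exact sequence
$$0\to\eta_2\to\nu\rho\times\St[2,k]\to\St[1,k]\to0$$
shows that $\rH_0(\St[1,k])=\rH_0(\nu\rho\times\St[2,k])$. Apply \eqref{orbit}
to this product. The terms with $c=0$ vanish because $\rH_*(\rho)=0$, and those
with $0<c<m$ vanish because $\rho$ is supercuspidal. For $c=m$ we have $L_1=0$.
The group $G_m$ acts on $\nu\otimes\nu\rho\otimes(\nu^2\rho)^\vee$, whose
coinvariants form a line, and $\On(L_2)$ acts on $\St[3,k]$. Therefore
$\mm(\St_k(\rho))=\mm(\St_{k-2}(\rho))$.
\end{proof}

\subsection{A finite formula for $\bb_k(\rho)$}

Return to the setting of \S\ref{types}, and write
$\bb(\theta)=\bb_k(\rho_\theta)$. Note that $k$ varies with $\theta$, and that
$\bb(\theta)=\mm(\rho_\theta)$ when $\theta$ is regular.

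\begin{proposition}\label{finite}
There is a $J$-stable compact open set $\Omega\subset X$ such that, for every
$\theta$, the coefficient of $[V]$ in $\bb(\theta)$ is
$\dim\Hom_J(\kappa\otimes R(\theta),C^\infty(\Omega))$.
\end{proposition}

\begin{proof}
By Proposition~\ref{EP}, the coefficient is $\sum_i(-1)^i\hk(Y_i)$. As an
$\cH_0$-bimodule, $\cH^+$ is the direct sum of the spaces $\cH_0T_w\cH_0$, where
$w$ runs over the shortest representatives of the $S_k$-double cosets in
$\Z_{\ge0}^k\rtimes S_k$. The module $\cH_0T_w\cH_0\otimes_{\cH_0}Y_i$ is
induced from the parabolic subalgebra attached to $S_k\cap wS_kw^{-1}$. So $\hk$
vanishes on it unless $w=\varpi_E^a1_r$ with $a\ge0$. In that case the module is
$Y_i$, with degrees raised by $2fa$. The resolution of $\cM^+$ therefore gives
$$\sum_j\hk(\cM^+_j)\,t^j=\frac1{1-t^{2f}}\sum_{i,j}(-1)^i\hk(Y_{i,j})\,t^j,$$
where $j$ denotes the degree. The sum on the right is a polynomial in $t$, and
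its value at $1$ is the coefficient we want. This value is the sum of any $2f$
consecutive coefficients of large degree on the left. By \eqref{green}, we may
take $\Omega=\{x\in X^+:a\le\val\det x<a+2f\}$, with $a$ large enough for each
of the finitely many $\theta$.
\end{proof}

\section{Orthogonal multiplicities}

\subsection{Linear relations among the $\bb(\theta)$}

When $f$ is even, put $\Lambda=q^{f/2}$, and let $A^\pm$ be the group of
characters $\chi$ of $\sT$ with $\chi^\Lambda=\chi^{\pm1}$. It has order
$\Lambda\mp1$, and it consists of the characters trivial on
$\{s\in\sT:s^\Lambda=s^{\mp1}\}$. In particular, its elements are trivial at
$-1$.

\begin{lemma}\label{relations}
If $f$ is odd, then $\bb(\theta)$ depends only on $\theta(-1)$. If $f$ is even,
then for all $\theta$ and all $\chi^\pm\in A^\pm$,
$$\bb(\theta)-\bb(\theta\chi^+)=\bb(\theta\chi^-)-\bb(\theta\chi^+\chi^-).$$
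\end{lemma}

\begin{proof}
By Proposition~\ref{finite} and Frobenius reciprocity, the coefficient of $[V]$
in $\bb(\theta)$ is the finite sum
$$\sum_{x\in J\backslash\Omega}\int_{J_x}\tr\kappa(g)\,\tr R(\theta)(\bar g)\,dg.$$
Here $J_x$ is the stabilizer of $x$, with volume one, and $\bar g$ is the image
of $g$ in $\GL_r(\f_E)$. By \cite[Theorem~4.2]{DL}, $\tr R(\theta)(\bar g)$ is a
linear combination, with coefficients independent of $\theta$, of the values
$\theta(s)$ at the elements $s\in\sT$ conjugate to the semisimple part of
$\bar g$. Thus $\bb(\theta)=\sum_s\phi(s)\theta(s)$, where $\phi$ does not depend
on $\theta$ and is supported on the $s$ that arise in this way.

Consider such $g$ and $s$. Compute the characteristic polynomial of $g$ over $F$
modulo $\varpi$, using the lattices $\varpi_E^i\gO_E^r$. Its roots are the
conjugates of $s$ over $\f$. Since $g$ lies in an orthogonal group, it is
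conjugate to $g^{-1}$ in $G$. So $s^{-1}$ is conjugate to $s$ over $\f$. Either
$s=\pm1$, or $\f(s)$ has an automorphism of order two over $\f$ that inverts
$s$.

If $f$ is odd, only the first case occurs. If $f$ is even, then in both cases
$s^\Lambda=s^{\pm1}$, because $s\mapsto s^\Lambda$ has order at most two on
$\f(s)$. Hence $(1-\chi^+(s))(1-\chi^-(s))=0$ on the support of $\phi$.
\end{proof}

\subsection{Comparison with supercuspidal representations}

In this subsection $p$ is odd. Let $\rho$ be a supercuspidal representation of
$G_m$, with $m=d[E:F]$ as above. Take the unramified extension of degree $d$ of
the maximal tamely ramified subextension of $E/F$, and let $\mathcal N(\rho)$ be
the image of its norm group in $F^\times/F^{\times2}$. In our notation,
Theorems 1.1, 1.3 and 1.4 of \cite{Z1} read as follows.

\begin{theorem}[Zou]\label{zou}
If $\rho$ is odd, then $\mm(\rho)=0$. If $\rho$ is even, then
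$$\mm(\rho)=\begin{cases}
\mu,&\text{if }|\mathcal N(\rho)|=4,\\
2+[\langle1,-a\rangle](1+[D]),&\text{if }\mathcal N(\rho)=\{1,a\},\ a\ne1,\\
3+[D],&\text{if }|\mathcal N(\rho)|=1.\end{cases}$$
The first case occurs exactly when $m$ is odd.
\end{theorem}

In particular, for regular $\theta$ the element $\bb(\theta)$ depends only on
$\theta(-1)$.

\begin{lemma}\label{cosets}
Let $f$ be even. Then $\bb$ is constant on each coset of $A^+$. Every such coset
contains a regular character, except for $A^+$ itself when $r$ is even.
\end{lemma}

\begin{proof}
The characters that are not regular form the union of the groups
$A_j=\{\chi:\chi^{Q^{1/j}}=\chi\}$, where $j$ runs over the primes dividing $r$.
If $r$ is even, then $A_2=A^+$. For odd $j$, the group $A_j\cap A^\pm$ has order
$\Lambda^{1/j}\mp1$. The numbers $\Lambda^{1/j}$ for odd $j$ are distinct powers
of $q$ between $3$ and $\Lambda^{1/3}$, and $\Lambda\ge27$ if there are any.
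Hence
$$\sum_{j\text{ odd}}(\Lambda^{1/j}+1)\le\tfrac29\Lambda,$$
since a nonempty sum is at most $\frac43\cdot\frac32\Lambda^{1/3}$. So a coset
of $A^+$ or of $A^-$ contains at most $2\Lambda/9$ elements of
$\bigcup_{j\text{ odd}}A_j$. As $2\Lambda/9<\Lambda-1$, this proves the second
assertion.

Now fix $\theta$ and $\chi^+\in A^+$. Since $|A^+\cap A^-|=2$, at most two
elements $\chi^-\in A^-$ satisfy $\theta\chi^-\in A^+$, or equivalently
$\theta\chi^+\chi^-\in A^+$. Since $2+4\Lambda/9<\Lambda+1$, we can choose
$\chi^-$ so that $\theta\chi^-$ and $\theta\chi^+\chi^-$ are both regular. They
agree at $-1$, so $\bb$ takes the same value at them. Lemma~\ref{relations} gives
$\bb(\theta)=\bb(\theta\chi^+)$.
\end{proof}

\begin{proposition}\label{bk}
Let $p$ be odd and $\rho$ supercuspidal. Then $\bb_k(\rho)=2$ for even $k$, and
$\bb_k(\rho)=\mm(\rho)$ for odd $k$.
\end{proposition}

\begin{proof}
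Apply \S\ref{types} to the endo-class of $\rho$ with $n=km$. After an unramified
twist, $\rho=\rho_\theta$ for some $\theta$. When $r$ is even, $\theta$ lies in
$A^+$ exactly when $d$ divides $r/2$, that is, when $k$ is even.

Suppose $k$ is even, so that $r$ and $f$ are even. There is an odd supercuspidal
representation $\rho'$ of $G_{[E:F]}$ with the same endo-class. Indeed, for this
group the parameter in \S\ref{types} is an arbitrary character of $\f_E^\times$,
and it can take either value at $-1$. The parameter $\theta'$ of $\St_r(\rho')$
also lies in $A^+$. By Lemmas \ref{cosets} and \ref{oddrho},
$$\bb_k(\rho)=\bb(\theta)=\bb(\theta')=\bb_r(\rho')=2.$$

Suppose $k$ is odd. Then there is a regular $\theta'$ with
$\theta'(-1)=\theta(-1)$ and $\bb(\theta')=\bb(\theta)$. For even $f$, this is
Lemma~\ref{cosets}. For odd $f$, it follows from Lemma~\ref{relations}, because a
generator of the character group of $\sT$ and its square are regular and differ
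at $-1$. Thus $\bb_k(\rho)=\mm(\rho_{\theta'})$.

The representation $\rho_{\theta'}$ has the parity of $\St_k(\rho)$, which is
that of $\rho$. Also $\mathcal N(\rho_{\theta'})=\mathcal N(\rho)$, since the
norm from an extension of odd degree is surjective on square classes. By
Theorem~\ref{zou}, $\mm(\rho_{\theta'})=\mm(\rho)$.
\end{proof}

\subsection{Main results}

\begin{theorem}\label{main}
Let $F$ be a finite extension of $\Q_p$. Let
$\pi=\delta_1\times\cdots\times\delta_l$ be an irreducible generic
representation of $\GL_n(F)$ or, more generally, a standard module.
\begin{enumerate}
\item The representation $\pi$ is distinguished by some orthogonal group if and
only if every $\delta_i$ is even.
\item We have $\mm(\pi)=\prod_i\mm(\delta_i)$, and $\rH_i(\On(V),\pi)=0$ for all
$V$ and all $i>0$.
\item If $p$ is odd, then the $\mm(\delta_i)$ are given by \eqref{gen} and
Theorem~\ref{zou}.
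\item If $p$ is odd, then $\sum_V\dim\Hom_{\On(V)}(\pi,1)=w(\pi)^2$. When this is
nonzero, every split orthogonal group distinguishes $\pi$. When $n\ge3$ is odd,
\eqref{oddn} holds with $v=w(\pi)/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (1) follows from Lemma~\ref{open} and Theorem~\ref{exist}. Statement
(2) follows from Lemma~\ref{open} and Proposition~\ref{series}. Statement (3)
follows from Propositions \ref{series} and \ref{bk}, since
$\sum_{k\text{ even}}2t^k/k=-\log(1-t^2)$.

For (4), let $\rho$ be even. In each case of Theorem~\ref{zou} we have
$\aug(\mm(\rho))=4$ and $\gamma(\mm(\rho))=2$. So \eqref{gen} gives
$$\aug(S_\rho)=\frac{1+t}{(1-t)^3}=\sum_k(k+1)^2t^k,\qquad
\gamma(S_\rho)=\frac1{(1-t)^2}=\sum_k(k+1)t^k.$$
For odd $\rho$, both series equal $(1-t^2)^{-1}$. By (2),
$\aug(\mm(\pi))=w(\pi)^2$ and $\gamma(\mm(\pi))=w(\pi)$. Lemma~\ref{twochars}
now gives \eqref{oddn}.

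Finally, suppose every $\delta_i$ is even, and compare elements of $\Q[\cW]$
coefficientwise. By \eqref{gen}, $\mm(\St_k(\rho))$ is at least $1$ for even $k$
and at least $\mm(\rho)$ for odd $k$. So if $\delta_i$ is a representation of
$G_{n_i}$, then $\mm(\delta_i)\ge1$ for even $n_i$ and $\mm(\delta_i)\ge\mu$ for
odd $n_i$. Since $\mu^2\ge1$, we get $\mm(\pi)\ge1$ for even $n$ and
$\mm(\pi)\ge\mu$ for odd $n$. This is the assertion about split groups.
\end{proof}

The next result holds for all $p$. For odd $p$ it recovers results of \cite{WZ}
and \cite{HzM}; the new case is $p=2$, where every depth-zero representation is
even. Define $\alpha\ge1$ by $\alpha+\alpha^{-1}=\sqrt N$.

\begin{theorem}\label{dyadic}
\begin{enumerate}
\item The Steinberg representations satisfy
$$\sum_{n\ge0}\mm(\St_n(1))\,t^n=\Bigl(\sum_V[V](-t)^{\dim V}\Bigr)^{-1},$$
where $V$ runs over the isometry classes of all dimensions.
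\item If $n\ge3$ is odd and $\pi$ is an even depth-zero supercuspidal
representation of $\GL_n(F)$, then \eqref{oddn} holds with
$v=(\alpha^n+\alpha^{-n})/(\alpha+\alpha^{-1})$.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\rH_i(\On(V),\C)=0$ for $i>0$. For $\dim V\ge3$, the special orthogonal
group is semisimple and this follows from \cite[Chapter~X, \S2]{BW}. For the
hyperbolic plane, it holds because a reflection acts by $-1$ on
$\rH_1(F^\times,\C)$. In the remaining cases $\On(V)$ is compact. Hence
$\ee(Z_n(1))=\sum_{\dim V=n}[V]$, and (1) follows from
Proposition~\ref{series}.

The numbers of quadratic spaces of dimensions $0,1,2,3,4,\dots$ are
$1$, $N$, $2N-1$, $2N$, $2N,\dots$. Under $\gamma$, the spaces of dimension at
least two cancel in pairs, except for the hyperbolic plane. So (1) gives
$$\aug(S_1)=\frac{1+t}{(1-t)(1-\alpha^2t)(1-\alpha^{-2}t)},\qquad
\gamma(S_1)=\frac1{(1-\alpha t)(1-\alpha^{-1}t)}.$$
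Taking logarithms, we find for odd $n$ that
$\aug(\bb_n(1))=(\alpha^n+\alpha^{-n})^2$ and
$\gamma(\bb_n(1))=\alpha^n+\alpha^{-n}$.

In (2), $\pi$ is an unramified twist of $\rho_\theta$ for a regular $\theta$ with
$\theta(-1)=1$. Here $f=n$ is odd, and the trivial character of $\sT$ is the
parameter of $\St_n(1)$. So Lemma~\ref{relations} gives $\mm(\pi)=\bb_n(1)$. Now
apply Lemma~\ref{twochars}.
\end{proof}

For $n=3$ we get $v=N-3$, which equals $5$ when $F=\Q_2$.

\appendix
\section{Global orthogonal periods}

In this appendix $F$ is a number field with ad\`ele ring $\A$, and
$[H]=H(F)\backslash H(\A)$. Let $\Pi$ be an irreducible cuspidal automorphic
representation of $\GL_n(\A)$ with $n\ge2$, realized on smooth cusp forms. Its
local components are generic.

\begin{theorem}\label{global}
Suppose that, for every place $v$, $\Pi_v$ is a product of even essentially
square-integrable representations. Then there are an $n$-dimensional quadratic
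space $V$ over $F$ and a form $\phi\in\Pi$ with $\int_{[\On(V)]}\phi(h)\,dh\ne0$.
\end{theorem}

By Theorem~\ref{main}, the hypothesis is necessary at the finite places.

After twisting, we may assume that $\Pi$ is trivial on the central subgroup
$\mathbb R_{>0}$, and hence unitary. We realize the representations $I(\Pi,s)$ on
one space and use $K$-finite vectors, where $K$ is the standard maximal compact
subgroup of $\GL_{2n}(\A)$. Let $M(s):I(\Pi,s)\to I(\Pi,-s)$ be the standard
intertwining operator, so that $M(s)M(-s)=1$. We need three known results.

\begin{itemize}
\item[\textbf{G1.}] (\cite{MW1}, \cite{Ar}, \cite{GS}.) Let $L(s)$ be the
complete $L$-function of $\Pi\times\Pi^\vee$, and $\epsilon(s)$ its epsilon
factor. Then $s(s-1)L(s)$ is entire, nonzero at $1$, and of polynomial growth in
vertical strips. We have
$$M(s)=\frac{L(2s)}{\epsilon(2s)L(1+2s)}\,M^*(s),\qquad
M^*(s)=\bigotimes_vM_v^*(s).$$
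On each $K_v$-type, $M_v^*(s)$ is rational in $q_v^{-s}$, or in $s$ if $v$ is
archimedean. For almost all $v$ it fixes the spherical vector. At $s=\frac12$ it
is holomorphic, and is a nonzero multiple of the standard local operator.

\item[\textbf{G2.}] (\cite{JR}.) The $[\Sp_{2n}]$-period of the residue at
$s=\frac12$ of the Eisenstein series attached to
$\otimes f'_v\in I(\Pi^\vee,\frac12)$ is a nonzero constant times
$\prod_v\ell'_v(f'_v)$. Here $\ell'_v$ is the integral of the trace over
$(P\cap\Sp_{2n})\backslash\Sp_{2n}$, the symplectic analogue of the form $\ell_v$
of \S\ref{pairing}.

\item[\textbf{G3.}] (\cite[II.1, II.2]{MW2}, \cite[\S2.5]{BCZ}.) Let
$\cF(s)\in I(\Pi,s)$ be entire and rapidly decreasing in vertical strips, with
values in a finite-dimensional space. Put
$$\varphi=\int_{\mathrm{Re}\,s=0}\cF(s)\,ds,\qquad
E_\cF(g)=\sum_{\xi\in P(F)\backslash\GL_{2n}(F)}\varphi(\xi g).$$
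The series of absolute values is bounded in $g$. For large $s_0$, the square of
the $L^2$-norm of $E_\cF$ is a constant times
$$\int_{\mathrm{Re}\,s=s_0}\bigl(\langle\cF(s),\cF(-\bar s)\rangle
+\langle M(s)\cF(s),\cF(\bar s)\rangle\bigr)\,ds.$$
\end{itemize}

Let $\ell=\otimes_v\ell_v$, a linear form on $I(\Pi,-\frac12)$. For almost all
$v$, the Iwasawa decomposition of $\On_{2n}$ shows that $\ell_v$ is nonzero on
the spherical vector, and we normalize this value to be $1$.

\begin{lemma}\label{globalnonzero}
Under the hypothesis of Theorem~\ref{global}, there is a factorizable $K$-finite
vector $f$ with $\ell(M^*(\frac12)f)\ne0$.
\end{lemma}

\begin{proof}
It suffices to show that $\ell_v\circ M_v^*(\frac12)\ne0$ for each $v$. The
contragredient of $I(\Pi_v,-\frac12)$ is $I(\Pi_v^\vee,\frac12)$. Let $\Sp_{2n}$
be the stabilizer of $y(1,0)$. For suitable measures,
$$\langle f_\Phi,f'\rangle=\int_{\Sp_{2n}\backslash G_{2n}}
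\Phi(g^{-1}\cdot y(1,0))\,\ell'_v(gf')\,dg,$$
since both sides unfold to the same integral over
$(P\cap\Sp_{2n})\backslash G_{2n}$.

The residue in G2 vanishes on the kernel of the operator $M^*(\frac12)$ for
$\Pi^\vee$. As every $\ell'_v$ is nonzero, G2 implies that each $\ell'_v$
vanishes on the kernel of the corresponding local operator. So $f_\Phi$ is
orthogonal to that kernel. This local operator is proportional to the transpose
of $M_v^*(\frac12)$ for $\Pi_v$. Hence $f_\Phi$ lies in the image of
$M_v^*(\frac12)$, or in its closure if $v$ is archimedean. Since $\ell_v$ is
continuous, Proposition~\ref{char} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Suppose that all the orthogonal periods of $\Pi$ vanish. Let $\cF$ be as in G3.
Since $[\On_{2n}]$ has finite volume, we may unfold $\int_{[\On_{2n}]}E_\cF$ as
an absolutely convergent sum over the $\On_{2n}(F)$-orbits of $n$-dimensional
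subspaces $L$. The stabilizers are as in \S\ref{orbits}.

If $c=0$, the term has an inner integral over $[\On(L)\times\On(L^\perp)]$ of an
element of $\Pi\otimes\Pi$, and this vanishes by assumption. If $0<c<n$, the
inner integral over $[U_0]$ vanishes by cuspidality. There is one orbit with
$c=n$. Its stabilizer has Levi factor $\{\diag(a,\tp a^{-1})\}$ and modulus
character $\nu(a)^{n-1}$, while $\cF(s)$ transforms under $a\in\mathbb R_{>0}$
by $\nu(a)^{n+2s}$. The integral of $\phi_1(a)\phi_2(\tp a^{-1})$ over
$\mathbb R_{>0}\backslash[\GL_n]$ is a nonzero multiple of the product of the
local trace forms. Mellin inversion therefore gives
\begin{equation}\label{unfold}
\int_{[\On_{2n}]}E_\cF(h)\,dh=C\,\ell(\cF(-\tfrac12)),\qquad C\ne0.
\end{equation}

Take $f$ as in Lemma~\ref{globalnonzero}. Choose a polynomial $d(s)$ in $s$ and
finitely many $q_v^{-s}$ such that $d(s)M^*(s)f$ is entire and $d(\frac12)\ne0$.
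Put
$$\psi(s)=e^{s^2}s\,(s+\tfrac12)^2(s-\tfrac12)\,L(1+2s)\,d(s).$$
By G1, both $\psi(s)$ and $\psi(s)M(s)f$ are entire and rapidly decreasing in
vertical strips. The first vanishes at $-\frac12$. The value of the second at
$\frac12$ is a nonzero multiple of $M^*(\frac12)f$. Hence
$$\cF(s)=\psi(s)f-\psi(-s)M(-s)f$$
satisfies the conditions of G3, and $\ell(\cF(-\frac12))\ne0$.

On the other hand, $M(s)\cF(s)=-\cF(-s)$. So the integral in G3 is the difference
of the integrals of the entire function $\langle\cF(s),\cF(-\bar s)\rangle$ over
the lines $\mathrm{Re}\,s=\pm s_0$. It vanishes by Cauchy's theorem. Thus
$E_\cF=0$, which contradicts \eqref{unfold}.
\end{proof}

\end{document}
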